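\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\vp{\varepsilon}

\begin{document}
\title{Equilateral sets from weakly null sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Freeman, Odell, Sari and
Schlumprecht that every infinite dimensional uniformly smooth Banach
space contains an infinite equilateral set. The proof differentiates
nothing, and it extends to all infinite dimensional reflexive spaces.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A set in a Banach space is \emph{equilateral} if all distances between
its distinct points are equal. By results of Brass \cite{B} and Dekster
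\cite{D}, an infinite dimensional Banach space has equilateral sets of
every finite size. It need not have an infinite one. Terenzi \cite{T}
renormed $\ell_1$ so as to exclude them, and further examples appear in
\cite{GM} and \cite{KW}. On the positive side, Mercourakis and
Vassiliadis \cite{MV} found infinite equilateral sets in all spaces
containing $c_0$, and Freeman, Odell, Sari and Schlumprecht \cite{FOSS}
found them in all infinite dimensional uniformly smooth spaces. The
proof in \cite{FOSS} adds one point at a time, each time solving a
system of distance equations. This requires stabilizing the norming
functionals, bounding the inverses of Jacobian matrices, and proving a
uniform inverse mapping theorem.

We prove the theorem of \cite{FOSS} without these tools. We show that a
Banach space contains an infinite equilateral set as soon as it contains
a normalized weakly null sequence $(z_n)_{n=1}^\infty$ with
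\begin{equation}\label{E:sep}
\inf_{m\neq n}\|z_m-z_n\|>1.
\end{equation}
Uniform smoothness is used only to supply such a sequence. For $i<j$, we
adjust the distance between the $i$-th and the $j$-th point by moving
the earlier point slightly towards or away from the later one. Baire's
theorem provides places where the two moves make the distance too small
and too large, respectively, and one application of Schauder's theorem
then makes all distances correct at once. The proof is complete at the
end of Section~\ref{S:main}. Section~\ref{S:refl} adds that it applies to
every infinite dimensional reflexive space. This settles a question of
Koszmider and Ryduchowski \cite[Question~27(1)]{KR}, to which we know of
no earlier answer.

Two ideas come from \cite{FOSS}: to start from a weakly null sequence
whose limiting distance $\lambda$ exceeds $1$, and to rescale points so
that their limiting distance to this sequence is exactly $\lambda$. The
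use of a fixed point theorem with one parameter for each pair of points
comes from \cite{B}, \cite{D} and \cite{SV}, and in the infinite case
from \cite{MV}. In those papers the norm is close to a Euclidean or a
supremum norm. The category argument is a variant of the classical ones
for generic differentiability of convex functions (see \cite{Ph}).

\section{Asymptotic distances}\label{S:asym}

All spaces are real; a complex space may be regarded as a real one. In
this section we find a sequence satisfying \eqref{E:sep}, and then show
how to push distances to its terms below and above their limit.

Recall that $X$ is \emph{uniformly smooth} if $\rho_X(r)/r\to0$ as
$r\to0^+$, where
$$\rho_X(r)=\sup\big\{\tfrac12\|x+ry\|+\tfrac12\|x-ry\|-1:
x,y\in S_X\big\}.$$
Such a space is reflexive \cite[Proposition~1.e.3]{LT}. The first lemma
is noted without proof in \cite{FOSS}, in terms of spreading models.

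\begin{lem}\label{L:sep}
Every infinite dimensional uniformly smooth Banach space $X$ contains a
normalized weakly null sequence satisfying \eqref{E:sep}.
\end{lem}

\begin{proof}
Choose $0<t<1$ so that $\rho_X(r)\le r/4$ for $r\le 4t$. Then
$$\|x+h\|+\|x-h\|\le 2\|x\|+t
\quad\text{whenever $\|x\|\ge\tfrac12$ and $\|h\|\le 2t$.}$$
By reflexivity, $X$ contains a normalized weakly null sequence $(z_n)$.
Take $f_n\in S_{X^*}$ with $f_n(z_n)=1$. We may assume that $(f_n)$
converges weakly to some $f$, and that $|f(z_m)|<t/4$ for all $m$. For
fixed $m$ we have $f_m(z_n)\to0$ and $f_n(z_m)\to f(z_m)$. So, after
passing to a subsequence, $|f_m(z_n)|<t/4$ for all $m\ne n$. For
$m\neq n$ put $x=z_m-z_n$ and $h=t(z_m+z_n)$. Then
$\|x\|\ge f_m(x)\ge\frac12$, and
$$2\|x\|+t\ge f_m(x+h)+f_n(h-x)\ge 2(1+t)-t/2.$$
Hence $\|z_m-z_n\|\ge1+t/4$.
\end{proof}

For the rest of this section, $(z_n)$ is a normalized weakly null
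sequence satisfying \eqref{E:sep} in an arbitrary separable Banach space
$X$. After passing to a diagonal subsequence, the limits
$$\tau(x)=\lim_{n\to\infty}\|x-z_n\|\quad(x\in X)
\qquad\text{and}\qquad \lambda=\lim_{n\to\infty}\tau(z_n)$$
exist. The first is uniform on compact sets, because the functions
involved are $1$-Lipschitz, and $\lambda>1$ by \eqref{E:sep}. The
function $\tau$ is convex and continuous, $\tau(0)=1$, and
$\|x\|\le\tau(x)\le\|x\|+1$ since $(z_n)$ is normalized and weakly null.

Thus the closed convex set $\{\tau\le\lambda\}$ lies between
$(\lambda-1)B_X$ and $\lambda B_X$. Its Minkowski functional $\mu$ is
continuous, sublinear, and positive away from $0$. For $x,y\neq0$ define
$$Px=\frac{x}{\mu(x)}\qquad\text{and}\qquad d(x,y)=\|Px-Py\|.$$
These maps are continuous, and $\|Px\|\le\tau(Px)=\lambda$. By
convexity, $(\tau(tz_n)-1)/t$ is nondecreasing in $t>0$. Comparing its
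values at $t=1$ and $t=1/\mu(z_n)$, we see that $\mu(z_n)$ lies between
$1$ and $(\tau(z_n)-1)/(\lambda-1)$. Hence $\mu(z_n)\to1$, so that
\begin{equation}\label{E:P}
\|Pz_n-z_n\|\to0.
\end{equation}

The next lemma takes the place of differentiability. It says that on a
dense open set, small moves along $z_n$ hardly change $\mu$.

\begin{lem}\label{L:flat}
For every $\eta>0$ there is a dense open set $G\subset X$ with the
following property. For each compact $K\subset G$ there are $\vp_0>0$
and $m\in\N$ such that
$$|\mu(u+sz_n)-\mu(u)|\le\eta|s|
\quad\text{for all $u\in K$, $|s|\le\vp_0$ and $n\ge m$.}$$
\end{lem}

\begin{proof}
Consider the increasing sequence of closed sets
$$F_m=\{u\in X:\mu(u+sz_n)\ge\mu(u)-\eta|s|
\text{ for all $s\in\R$ and $n\ge m$}\}.$$
They cover $X$. Indeed, given $u$, the Hahn--Banach theorem yields
$f\in X^*$ with $f\le\mu$ and $f(u)=\mu(u)$. Then
$\mu(u+sz_n)\ge\mu(u)+sf(z_n)$, and $f(z_n)\to0$. By Baire's theorem,
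$G=\bigcup_m\operatorname{int}F_m$ is dense. If $K\subset G$ is compact,
then $K+\vp_0B_X\subset F_m$ for some $m$ and some $\vp_0>0$. For $u,s,n$
as in the statement, both $u$ and $u+sz_n$ belong to $F_m$, and this
gives the two required inequalities.
\end{proof}

If $(z_n)$ is the unit vector basis of $\ell_2$, then $\lambda=\sqrt2$
and $P$ is the usual normalization. In that case the following lemma
says that tilting a vector towards or away from a distant $z_n$ makes
its angle with $z_n$ acute or obtuse.

\begin{lem}\label{L:sign}
There is an open set $U\subset X\setminus\{0\}$, whose closure contains
$z_n$ for all large $n$, with the following property. If $K\subset U$ is
compact and $\vp>0$ is small enough, then for all large $n$,
\begin{equation}\label{E:sign}
d(u+\vp z_n,z_n)<\lambda<d(u-\vp z_n,z_n)\quad\text{for all }u\in K.
\end{equation}
\end{lem}

\begin{proof}
Fix $\eta>0$ with $1+\lambda\eta<\lambda$, and let $G$ be given by
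Lemma~\ref{L:flat}. The open set
$V=\{u\ne0:\|Pu\|+\lambda\eta<\lambda\}$ contains $z_n$ for all large
$n$, by \eqref{E:P}. Put $U=V\cap G$, which is dense in $V$.

Let $K\subset U$ be compact, take $\vp_0$ and $m$ from
Lemma~\ref{L:flat}, and fix $\vp>0$ smaller than $\vp_0$ and
$\min_K\mu$. For $u\in K$, $s=\pm\vp$ and $n\ge m$, write
$$\sigma=\frac{s}{\mu(u)}\in(-1,1)\qquad\text{and}\qquad
y=\frac{u+sz_n}{\mu(u)}=Pu+\sigma z_n.$$
Then $|\mu(y)-1|\le\eta|\sigma|<1$. In particular $y\ne0$, and
$Py=P(u+sz_n)$. Since $y=\mu(y)Py$, we have the identity
$$Py-z_n=(1-\sigma)(Pu-z_n)+\sigma Pu+(1-\mu(y))Py.$$
The last two terms together have norm at most
$|\sigma|(\|Pu\|+\lambda\eta)$. Also $\|Pu-z_n\|\to\tau(Pu)=\lambda$
uniformly on $K$. Using \eqref{E:P}, we obtain
$$\big|d(u+sz_n,z_n)-(1-\sigma)\lambda\big|
\le|\sigma|\big(\|Pu\|+\lambda\eta\big)+o(1)$$
as $n\to\infty$, uniformly for $u\in K$. As $K$ is a compact subset of
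$V$, for all large $n$ the right side is less than $|\sigma|\lambda$
throughout $K$. The cases $s=\vp$ and $s=-\vp$ are the two halves of
\eqref{E:sign}.
\end{proof}

\section{A Hilbert cube version of the Poincar\'e--Miranda Theorem}
\label{S:cube}

Let $I$ be a countable set and give $Q=[-1,1]^I$ the product topology.
By Schauder's theorem, every continuous map from $Q$ to itself has a
fixed point. We use this in the following well known form, which for
finite $I$ is the Poincar\'e--Miranda theorem \cite{Mi}.

\begin{prop}\label{P:cube}
For each $\alpha\in I$ let $g_\alpha:Q\to\R$ be continuous, with
$g_\alpha(a)<0$ when $a_\alpha=1$ and $g_\alpha(a)>0$ when
$a_\alpha=-1$. Then the functions $g_\alpha$ have a common zero.
\end{prop}

\begin{proof}
Let $T(a)_\alpha$ be the point of $[-1,1]$ nearest to
$a_\alpha+g_\alpha(a)$. The continuous map $T:Q\to Q$ has a fixed point
$a$. If $g_\alpha(a)>0$ then $a_\alpha=1$, and if $g_\alpha(a)<0$ then
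$a_\alpha=-1$. Both cases contradict the hypothesis.
\end{proof}

\section{Building the equilateral sequence}\label{S:main}

Our points will have the form $x_i=P(p_i+\sum_{j>i}a_{i,j}h_j)$, where
$p_j$ is close to a term of $(z_n)$ and $h_j$ is a small multiple of the
same term. The coefficient $a_{i,j}\in[-1,1]$ controls the distance from
$x_i$ to $x_j$. Since Lemma~\ref{L:sign} is uniform on compact sets, the
coefficients of the earlier vectors $h_k$ do not interfere with this
control. The later $h_k$ will be too small to interfere.

\begin{thm}\label{T:main}
Let $X$ be an infinite dimensional uniformly smooth Banach space or,
more generally, a Banach space containing a normalized weakly null
sequence which satisfies \eqref{E:sep}. Then $X$ contains an infinite
equilateral set.
\end{thm}

\begin{proof}
By Lemma~\ref{L:sep}, in either case we have a normalized weakly null
sequence $(z_n)$ satisfying \eqref{E:sep}. We replace $X$ by its closed
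linear span, and take $\lambda$, $P$, $d$ and $U$ as in
Section~\ref{S:asym}. Starting from $K_0=\emptyset$ and $\delta_0=1$, we
choose vectors $p_j,h_j$ and numbers $0<\delta_j<\|p_j\|$ so that for all
$j\ge1$:
\begin{enumerate}
\item $\|h_j\|\le\delta_{j-1}/2$ and $\delta_j\le\delta_{j-1}/2$;
\item the compact set
$K_j=\{p_j\}\cup\{u+th_j:u\in K_{j-1},\ |t|\le1\}$ lies in $U$;
\item for all $u\in K_{j-1}$ and $w,w'\in\delta_jB_X$,
$$d(u+h_j+w,\,p_j+w')<\lambda<d(u-h_j+w,\,p_j+w').$$
\end{enumerate}
At step $j$, Lemma~\ref{L:sign} gives $0<\vp\le\delta_{j-1}/2$ and $n$
such that $K_{j-1}+\vp B_X\subset U$, $z_n\in\overline U$, and
\eqref{E:sign} holds on $K_{j-1}$. Put $h_j=\vp z_n$. By continuity and
compactness, there is $0<\delta_j<\delta_{j-1}/2$ such that the arguments
of $d$ in \eqref{E:sign} stay nonzero, and the inequalities stay true,
when each argument is moved by at most $2\delta_j$. Any $p_j\in U$ with
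$\|p_j-z_n\|<\delta_j$ now completes the step.

Let $I=\{(i,j)\in\N^2:i<j\}$, and for $a\in Q=[-1,1]^I$ set
$$y_i(a)=p_i+\sum_{k>i}a_{i,k}h_k.$$
By (1), $\sum_{k>j}\|h_k\|\le\delta_j$ for every $j$. Hence each $y_i$
is continuous on $Q$ and never vanishes. For $i<j$ we can write
$$y_i(a)=u+a_{i,j}h_j+w\qquad\text{and}\qquad y_j(a)=p_j+w',$$
where $u=p_i+\sum_{i<k<j}a_{i,k}h_k\in K_{j-1}$ and
$w,w'\in\delta_jB_X$. So by (3), the continuous function
$$g_{i,j}(a)=d\big(y_i(a),y_j(a)\big)-\lambda$$
is negative when $a_{i,j}=1$ and positive when $a_{i,j}=-1$.
Proposition~\ref{P:cube} gives a common zero $a$ of these functions. The
points $x_i=Py_i(a)$ then satisfy $\|x_i-x_j\|=\lambda$ for all $i<j$.
\end{proof}

\section{Reflexive spaces}\label{S:refl}

This section is not needed for the uniformly smooth case. H\'ajek, Kania
and Russo \cite[Section~4.1]{HKR}, continuing work of Elton and Odell
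\cite{EO}, proved that every boundedly complete basic sequence has a
normalized block sequence satisfying \eqref{E:sep}. Combined with
Theorem~\ref{T:main}, this gives the following. We include a short
version of their argument.

\begin{cor}
Every infinite dimensional reflexive Banach space contains an infinite
equilateral set.
\end{cor}

\begin{proof}
Fix a basic sequence in the space, with basis constant $M$. It is
shrinking and boundedly complete by James's theorem \cite{J}, so each of
its normalized block sequences is weakly null and has unbounded partial
sums. By Theorem~\ref{T:main}, it suffices to find one that satisfies
\eqref{E:sep}.

Suppose there is none. Then every attempt to build a
$(1+2^{-k})$-separated normalized block sequence stops after finitely
many terms. This yields successively supported nonempty finite sets
$B_1,B_2,\dots$ of normalized blocks, such that every normalized block
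supported after $B_k$ is within $1+2^{-k}$ of a member of $B_k$. If $w$
is a block supported after $B_k$ and $r=\|w\|>0$, there is therefore
$b\in B_k$ with $\|b+w/r\|\le1+2^{-k}$. It follows that
$$\|b+w\|\le\max(1,r)+2^{-k},$$
by the triangle inequality if $r\ge1$, and by writing
$b+w=(1-r)b+r(b+w/r)$ if $r<1$. Starting with any $b_N\in B_N$ and
working backwards, we find $b_k\in B_k$ with $\|b_1+\dots+b_N\|\le2$. All
initial partial sums then have norm at most $2M$. As $N$ is arbitrary
and each $B_k$ is finite, K\"onig's lemma gives a normalized block
sequence with bounded partial sums, a contradiction.
\end{proof}

\end{document}
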